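\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openQ}[theorem]{Open Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\bin}{\mathrm{bin}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\LWE}{\mathrm{LWE}}
\newcommand{\pk}{\mathit{pk}}
\newcommand{\ct}{\mathit{ct}}
\newcommand{\Setup}{\mathsf{Setup}}
\newcommand{\Key}{\mathsf{Key}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\Qry}{\mathsf{Qry}}
\newcommand{\bc}{\mathbf{c}}
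\newcommand{\ba}{\mathbf{a}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf Hardness of Distribution-Free Private Data Release\\ via Learning with Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{distribution-free} data release algorithm may sample the distribution of the queries it will be asked, and may answer some of those queries incorrectly. Hardt, Rothblum and Servedio introduced this relaxation as a route to efficient differential privacy. They asked whether it allows conjunctions over $\zo^d$ to be released in polynomial time from $\poly(d)$ records.

We show that the relaxed task is intractable for natural query classes, assuming that learning with errors (LWE) is hard. Let $\lambda$ be the LWE dimension and $\alpha$ the error. We rule out private algorithms that use polynomial time and polynomially many records for:
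\begin{enumerate}
\item Conjunctions of $o(\log d)$ attributes with $\alpha=d^{-o(1)}$, if LWE needs time $2^{\lambda^\theta}$ for some $\theta>2/3$. In particular, complexity $\poly(d,1/\alpha)$ is impossible.
\item Parities and halfspaces with any constant $\alpha<1/2$, if the same holds for some $\theta>5/6$.
\item Halfspaces with $\alpha=1/d$, if LWE is merely hard for polynomial-size circuits.
\end{enumerate}
In each case an efficient $(\eps,\delta)$-private algorithm on $n$ records answers a random query accurately with probability at most $1/2+n\delta+o(1)$. This holds even if the algorithm is given the code of the query sampler and may output an arbitrary circuit. The proof constructs a public-key encryption scheme whose decryption consists of inner products, and for which no efficient algorithm can privately turn many keys into a decoder. The case of conjunctions with constant error remains open.
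\end{abstract}

\section{Introduction}

A curator holds a database $D$ of $n$ records from $\zo^d$. She wants to publish a differentially private~\cite{DMNS06} synopsis from which anyone can estimate the answers to a class of counting queries. If computation is free, $\poly(d,1/\alpha)$ records suffice to reach error $\alpha$ on all conjunctions, all parities or all halfspaces~\cite{BLR08,HR10}. The algorithms behind these bounds take time exponential in $d$.

Hardt, Rothblum and Servedio~\cite{HRS12} sought efficiency by weakening the goal. Their algorithm draws samples from a distribution $G$ over queries, and its synopsis has to be accurate only on most queries from $G$. It is \emph{distribution-free} if it works for every $G$. They reduced this task to a learning problem and released $k$-way conjunctions from $d^{\tilde O(\sqrt k)}$ records. They also released parities in polynomial time when $G$ is uniform. Their paper ends by asking whether conjunctions have a distribution-free algorithm with constant error, $\poly(d)$ records and polynomial running time. A second version of the question allows time $\poly(d^k)$ for $k$-way conjunctions.

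\paragraph{This Work.}
We prove lower bounds in this model for conjunctions, parities and halfspaces, with no restriction on the form of the synopsis. Two obstacles have to be overcome together.
\begin{itemize}
\item The hard queries cannot be kept secret. The algorithm sees as many of them as it likes, and in our construction it can even generate them together with their approximate answers.
\item The queries are too simple to run a general decryption circuit. Known cryptographic lower bounds that survive the first obstacle use queries that evaluate such circuits.
\end{itemize}
For conjunctions we fall short of the question as posed in~\cite{HRS12}. Our error is $d^{-o(1)}$ rather than constant, and we do not rule out time $\poly(d^k)$. For parities and halfspaces we reach every constant error below $1/2$.

\subsection{Private Data Release Breaks Learning with Errors}

Call a query class \emph{$(\alpha,n,T)$-hard} if, for some distribution over pairs $(G,D)$ with $|D|=n$, every $(\eps,\delta)$-private algorithm of complexity $T$ answers $q\sim G$ to within $\alpha$ with probability at most $1/2+n\delta+o(1)$. Complexity covers both producing and evaluating the synopsis; see Definition~\ref{def:hard}. We write $\LWE_\theta$ for the assumption that LWE in dimension $\lambda$ with polynomial modulus is $2^{\lambda^\theta}$-hard. The best known attacks take time $2^{\Omega(\lambda)}$, so the assumption is consistent with current knowledge for every $\theta<1$.

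All our results come from one encryption scheme. Its keys become records and its ciphertexts become queries.

\begin{theorem}[No Private Decoders, Simplified]
Assuming LWE, there is a public-key bit encryption scheme with an adjustable parameter $t$ and the following properties.
\begin{enumerate}
\item To decrypt, a key holder computes $t$ inner products of length $2\lambda$, which select one vector of the ciphertext. She then computes one inner product of length $\tilde O(\lambda^2/t)$ with that vector.
\item No efficient $(\eps,\delta)$-private algorithm, given the public key and $n$ keys, outputs a decoder that is correct with probability above $1/2+n\delta+o(1)$.
\end{enumerate}
\end{theorem}

The scheme does not depend on $n$, which may be far larger than the length of a key. The formal statement is Theorem~\ref{thm:main}.

\paragraph{Related Work: Privacy and Traitor Tracing.}
Dwork et al.~\cite{DNRRV09} showed that traitor tracing makes private release hard for the queries that evaluate the scheme's decryption circuit. Later work strengthened this connection~\cite{Ull13,BZ14,KMUZ16,GKRW18}. Kowalczyk et al.~\cite{KMUW18} obtained hardness from one-way functions, but their security argument allows only two ciphertexts to be seen. It does not apply once the query distribution can be sampled.

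The closest construction to ours is the LWE-based traitor tracing of Goyal, Koppula and Waters~\cite{GKW18}. It gives distribution-free hardness for a class defined by its own, much more complex, decryption algorithm. We take from it the plan of enforcing a tracing policy with attribute-based encryption, and we replace its mixed functional encryption by a single noisy linear test. Our hybrids rebuild the key distribution at each step, as in~\cite{GKRW18}. They use a second-moment argument in the spirit of~\cite{KMUZ16}. The encryption layer is a variant of the inner-product scheme of~\cite{AFV11} over an extension field~\cite{ABB10,Xag13}, with the trapdoors of~\cite{MP12} and the rejection sampler of~\cite{LW15}. We prove what we need about it from scratch.

\subsection{Applications (Part I): Conjunctions}

\begin{theorem}[Hardness for $k$-way Conjunctions]\label{thm:conj}
Assume $\LWE_\theta$ with $2/3<\theta<1$. Fix constants $\kappa$ and $c$ with
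\[
\tfrac1\theta-\tfrac12<\kappa<1
\qquad\text{and}\qquad
1<c<\theta\left(\kappa+\tfrac12\right).
\]
Let $k=\lceil(\log d)^\kappa\rceil$ and $T=2^{(\log d)^c}$. For every $n$ with $d\le n\le T$, monotone $k$-way conjunctions are $(8^{-k},n,T)$-hard.
\end{theorem}

Here $8^{-k}=d^{-o(1)}$ and $T=d^{\omega(1)}$. So no distribution-free algorithm releases conjunctions with time and database size $\poly(d,1/\alpha)$, or even $\poly(d,2^k,1/\alpha)$. As $\theta$ and $\kappa$ approach $1$, the exponent $c$ can approach $3/2$. An algorithm that is accurate on all queries is in particular distribution-free, so the bound covers such algorithms too.

\paragraph{Related Work on Conjunctions.}
Thaler, Ullman and Vadhan~\cite{TUV12} release all $k$-way conjunctions with constant error using $d^{O(\sqrt k)}$ time and records. Other tradeoffs between time and database size appear in~\cite{CTUW14,DNT15}. The lower bound of Ullman and Vadhan~\cite{UV11} concerns synthetic data, and that of Gupta et al.~\cite{GHRU11} concerns statistical query algorithms. We know of no earlier lower bound for unrestricted distribution-free release of conjunctions.

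Our embedding splits a long inner product into table lookups. Related reductions from LWE to sparse problems appear in learning theory~\cite{BBTV25,Var26}. Hardness of learning does not by itself give hardness of release, because the curator holds the whole database.

\subsection{Applications (Part II): Parities and Halfspaces}

\begin{theorem}[Hardness with Constant Error]\label{thm:const}
Assume $\LWE_\theta$ with $5/6<\theta<1$. Fix $\alpha<1/2$ and $1<c<6\theta/5$, and let $T=2^{(\log d)^c}$. For every $n\le T$, both parities and halfspaces are $(\alpha,n,T)$-hard.
\end{theorem}

Answering $1/2$ to every query gives error $1/2$, so the range of $\alpha$ is optimal. The theorem also shows that the polynomial-time parity algorithm of~\cite{HRS12} cannot be extended from the uniform distribution to all distributions. With smaller error, the standard assumption is enough.

\begin{theorem}[Hardness from Standard LWE]\label{thm:std}
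Assume that LWE is hard for polynomial-size circuits. For every constant $c\ge1$ and every $n$ with $d\le n\le d^c$, halfspaces are $(1/d,n,d^c)$-hard.
\end{theorem}

\section{Preliminaries}

\paragraph{Databases, queries and privacy.}
A database is a tuple $D\in(\zo^d)^n$. A counting query $q$ is a predicate on $\zo^d$, and $f^D(q)$ is the fraction of records that satisfy it. We consider monotone conjunctions, parities, and halfspaces with integer weights of at most $d$ bits. Logarithms are binary.

A randomized algorithm $\mathcal A$ is \emph{$(\eps,\delta)$-private} if
\[
\Pr[\mathcal A(D)\in E]\le e^\eps\Pr[\mathcal A(D')\in E]+\delta
\]
for every event $E$ and all $D,D'$ that differ in one position. Integrating over thresholds gives, for every function $\phi$ with values in $[0,M]$,
\begin{equation}\label{eq:dp}
\E\phi(\mathcal A(D))\le e^\eps\E\phi(\mathcal A(D'))+\delta M.
\end{equation}

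A \emph{release algorithm of complexity $T$} is a randomized circuit of size at most $T$. It reads $D$, may draw samples from $G$, and may read the description of a circuit that samples $G$. It outputs a circuit $S$ of size at most $T$ that maps queries to $[0,1]$. Privacy is required for each fixed $G$ and sampler.

\begin{definition}\label{def:hard}
A query class is \emph{$(\alpha,n,T)$-hard} if there is a distribution over pairs $(G,D)$, where $|D|=n$ and $G$ comes with a sampler of size $\poly(d)$, with the following property. Every $(\eps,\delta)$-private release algorithm of complexity $T$ with $\eps\le\log d$ satisfies
\[
\Pr_{(G,D),\ S,\ q\sim G}\left[\,|S(q)-f^D(q)|\le\alpha\,\right]\le\tfrac12+n\delta+o(1)\qquad\text{as } d\to\infty.
\]
\end{definition}

An $(\alpha,\beta,\gamma)$-accurate algorithm in the sense of~\cite{HRS12} makes this probability at least $(1-\beta)(1-\gamma)$. Hardness therefore excludes, for example, $\beta=\gamma=1/4$ with $\delta=o(1/n)$.

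\paragraph{Learning with errors.}
Let $\lambda$ be a power of two, and let $p$ be the least prime that is at least $\lambda^6$. For $a\in\Z_p$, let $|a|$ be the distance from $a$ to $0$ modulo $p$. Let $\chi$ be a distribution on the integers in $[-\lambda,\lambda]$ with a sampler of size $\poly(\lambda)$. The usual choice is a truncated discrete Gaussian of parameter $2\sqrt\lambda$~\cite{Reg09}. Circuits may draw uniform elements from intervals of integers.

The LWE problem is to distinguish independent samples $(\ba,\ip{\bs}{\ba}+g)$ from uniform ones. Here $\bs\in\Z_p^\lambda$ is a uniform secret shared by the samples, $\ba\in\Z_p^\lambda$ is uniform, and $g\sim\chi$.

\begin{definition}
A function $\Lambda(\lambda)$ with $\lambda^{\omega(1)}\le\Lambda\le2^{\lambda/2}$ is a \emph{hardness bound} if, for all large $\lambda$, every circuit of size at most $\Lambda$ has advantage at most $1/\Lambda$ in the LWE problem. The \emph{standard assumption} is that some hardness bound exists. The assumption $\LWE_\theta$ is that $2^{\lambda^\theta}$ is a hardness bound.
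\end{definition}

Given a hardness bound, we call a quantity \emph{feasible} if it is at most $\Lambda^{o(1)}$, and \emph{negligible} if it is at most $\Lambda^{-1+o(1)}$. Thus $\poly(\lambda)$ is feasible, $2^{-\lambda/2}$ is negligible, and a feasible multiple of a negligible quantity is negligible. The notation $\tilde O$ hides powers of $\log\lambda$.

We use the leftover hash lemma with side information in the following form.

\begin{lemma}[\cite{DORS08}]\label{lem:lhl}
Let $A\in\Z_p^{\lambda\times m}$, $r\in\zo^m$ and $U\in\Z_p^\lambda$ be independent and uniform. For every $\phi:\zo^m\to\Z_p$, the statistical distance between $(A,Ar,\phi(r))$ and $(A,U,\phi(r))$ is at most $\frac12\sqrt{p^{\lambda+1}/2^m}$.
\end{lemma}

\section{Hardness of Data Release via Linear Decryption}

\subsection{Keys, ciphertexts, decoders}

Fix a divisor $t$ of $\lambda$. Let $\F$ be the field with $p^t$ elements, let $\Tr:\F\to\Z_p$ be its trace, and put $s=2\lambda/t$. We identify $\Z_p^\lambda$ with $\F^{\lambda/t}$ by a $\Z_p$-linear map, so vectors in $\Z_p^\lambda$ can be multiplied by elements of $\F$.

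An \emph{identity} is a vector $x\in\Z_p^{2\lambda}$. A \emph{policy} is a vector $\tau\in\Pi=\Z_p^{2\lambda-1}\times\{1\}$. The trace form is nondegenerate, so we can fix $\Z_p$-linear bijections $x\mapsto\hat x$ and $\tau\mapsto\hat\tau$ from $\Z_p^{2\lambda}$ to $\F^s$ such that
\[
\tau*x:=\sum_{a=1}^s\hat\tau_a\hat x_a
\qquad\text{satisfies}\qquad
\Tr(\tau*x)=\ip{\tau}{x}.
\]
Let $V=\{v\in\F:|\Tr v|>\lambda^2\}$. We say that $\tau$ \emph{excludes} $x$ if $|\ip\tau x|\le\lambda^2$, or equivalently if $\tau*x\notin V$. For a fixed policy and a uniform identity, $\tau*x$ is uniform in $\F$. So exclusion has probability $(2\lambda^2+1)/p=o(1)$.

\begin{definition}[Scheme and standard experiment]
A \emph{scheme of length $L$} has three algorithms.
\begin{itemize}
\item $\Setup$ outputs a public key $\pk$ and a master secret.
\item $\Key(x)$ uses the master secret to output a key $(x,z,w)$, where $z\in\Z_p^\lambda$ and $w\in\Z_p^L$.
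\item $\Enc(\pk,\tau,b)$ outputs a ciphertext $\ct=(\tau,(\bc_v)_{v\in V})$ for a bit $b$, where $\bc_v\in\Z_p^L$.
\end{itemize}
The \emph{standard experiment} runs $\Setup$ and generates keys $(x_j,z_j,w_j)$ for $n$ independent uniform identities. It then independently encrypts a uniform bit $b$ under a uniform policy $\tau$.
\end{definition}

\begin{definition}[Pirate]
A \emph{pirate} is a randomized circuit $\mathcal M$ that reads $\pk$ and $n$ keys and outputs a \emph{decoder} $h$. A decoder is a randomized circuit from ciphertexts to bits. The pirate is $(\eps,\delta)$-private if, for every $\pk$, it is so as a function of the list of keys.
\end{definition}

\subsection{Statement of the main theorem}

\begin{theorem}[Main Result: No Private Decoders]\label{thm:main}
Let $\Lambda$ be a hardness bound, and suppose that $n$ and $|\F|$ are feasible. There is a scheme of length $L=O(\lambda^2\log\lambda/t)$, whose encryption circuit has size $|\F|\cdot\poly(\lambda)$, such that the standard experiment has the following properties.
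\begin{enumerate}
\item[(a)] For all $v\in V$ and $j\le n$,
\[
\ip{\bc_v}{w_j}=b\lfloor p/2\rfloor-\ip{\sigma_v}{(\tau*x_j-v)z_j}+\xi_{v,j},
\qquad |\xi_{v,j}|\le p/\sqrt\lambda.
\]
Here $\sigma_v\in\Z_p^\lambda$ is uniform, and is independent of the keys, $\tau$, $b$ and all the $\xi$'s.
\item[(b)] With probability $1-o(1)$, the vectors $z_1,\dots,z_n$ are pairwise linearly independent over $\F$.
\item[(c)] If $\mathcal M$ is an $(\eps,\delta)$-private pirate of feasible size and $e^\eps$ is feasible, then its decoder satisfies
\[
\Pr[h(\ct)=b]\le\tfrac12+n\delta+o(1).
\]
\end{enumerate}
\end{theorem}

By (a), a key that is not excluded recovers $b$ from the vector $\bc_v$ with $v=\tau*x_j$. The term $n\delta$ in (c) is needed up to a constant factor, since publishing a random key with probability $n\delta$ is $(0,\delta)$-private.

\begin{definition}[Embedding]
An \emph{$\alpha$-embedding} of the scheme in a query class consists of a threshold $\eta$ and randomized circuits $\Rec_1,\dots,\Rec_n,\Qry$ of size $\poly(d)$, run with independent coins. The circuit $\Rec_j$ maps the $j$-th key to the $j$-th record of a database $D$, and $\Qry$ maps $\ct$ to a query $q$ in the class. In the standard experiment we require
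\[
\Pr\left[(-1)^b\,(f^D(q)-\eta)>\alpha\right]=1-o(1).
\]
\end{definition}

\begin{corollary}\label{cor:main}
Suppose that $d,n,T$ are feasible and that $\lambda,|\F|\le\poly(d)$. A class that has an $\alpha$-embedding is $(\alpha,n,T)$-hard.
\end{corollary}

\begin{proof}
Let $D$ be as in the embedding. Let $G$ be the law of $\Qry(\Enc(\pk,\tau,b))$ for uniform $\tau$ and $b$. Its sampler has size $\poly(d)$ and is determined by $\pk$.

Given a private release algorithm, define a pirate as follows. It converts the keys to records and runs the algorithm to obtain $S$. Its decoder outputs $0$ if $S(\Qry(\ct))>\eta$, and outputs $1$ otherwise. Each key affects only one record, so the pirate is $(\eps,\delta)$-private. Its size is feasible. The decoder is correct whenever $S$ has error at most $\alpha$ and the event in the definition of an embedding occurs. Now apply Theorem~\ref{thm:main}(c).
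\end{proof}

\subsection{Informal proof overview}

\paragraph{From random policies to a policy that excludes everyone.}
The pirate's input says nothing about the policy of the challenge ciphertext. We gradually correlate that policy with the identities, until it excludes all $n$ of them. Attribute-based encryption then hides $b$. It remains to show that excluding one more identity barely changes the decoder's success.

\paragraph{Excluding one more identity.}
Suppose that the first $i$ identities were excluded by every member of a large family of policies, and that the challenge policy were a random member. Excluding identity $i+1$ would then amount to reweighting the family. The weights are pairwise independent functions of that identity. By privacy, the decoder is almost uncorrelated with them.

\paragraph{Restoring the family.}
Each reweighting uses up some of the family's entropy. The family has fewer than $\lambda$ bits of entropy, while $n$ is much larger. LWE lets us replenish it. Identities that are excluded by a single given policy are indistinguishable from identities that are excluded by a fresh large family containing it. We can therefore start again after every step.

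\paragraph{Keeping decryption short.}
Over $\Z_p$, the encryption layer would decrypt with an inner product of length about $\lambda^2$. Our embeddings of an inner product of length $L$ need $\log d$ to be at least about $\sqrt L$. That would make $d$ exponential in $\lambda$, and no hardness would remain. Working over $\F$ shortens the inner product by a factor of $t$. The price is a ciphertext with about $p^t$ components. Balancing these costs gives the exponents $2/3$ and $5/6$.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{The scheme and its keys}

Set
\[
\ell=\lceil\log p\rceil,\qquad m=3\lambda\ell,\qquad \nu=(s+1)\lambda\ell,\qquad W=4m\nu,\qquad L=1+m+\nu.
\]
Let $\bin:\Z_p^\lambda\to\zo^{\lambda\ell}$ write each coordinate in binary, and let $J$ be the matrix with $J\,\bin(z)=z$. For $\pi\in\F$, let $H(\pi)\in\Z_p^{\lambda\times\lambda}$ be the matrix of multiplication by $\pi$. For every identity put $\hat x_0=1$.

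A public key consists of $A\in\Z_p^{\lambda\times m}$, matrices $B_0,\dots,B_s\in\Z_p^{\lambda\times\lambda\ell}$, and $u\in\Z_p^\lambda$. Let $\mathcal K_x$ be the set of pairs $(r,z)\in\{-W,\dots,W\}^m\times\Z_p^\lambda$ with
\begin{equation}\label{eq:key}
Ar+\sum_{a=0}^sB_a\,\bin(\hat x_az)=u.
\end{equation}
A \emph{trapdoor for} $\pi=(\pi_0,\dots,\pi_s)\in\F^{s+1}$ is a list of matrices $R_a\in\zo^{m\times\lambda\ell}$ such that $B_a=AR_a-H(\pi_a)J$ for all $a$.

\begin{lemma}[Sampling keys]\label{lem:sample}
Suppose we are given a trapdoor for $\pi$ and an identity $x$ with $\Delta:=\sum_{a=0}^s\pi_a\hat x_a\ne0$. There is a $\poly(\lambda)$-time trial that succeeds with probability at least $1/2$. Conditioned on success, its output is uniform in $\mathcal K_x$.
\end{lemma}

\begin{proof}
Draw $r'$ uniformly from $\{-W-\nu,\dots,W+\nu\}^m$ and set
\[
z=\Delta^{-1}(Ar'-u),\qquad r=r'-\sum_aR_a\,\bin(\hat x_az).
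\]
The trial succeeds if $\|r\|_\infty\le W$.

Under the substitution $r'=r+\sum_aR_a\bin(\hat x_az)$, equation~\eqref{eq:key} reads $Ar'-\Delta z=u$. So $r'\mapsto(r,z)$ is a bijection from $\Z^m$ onto the solutions of~\eqref{eq:key} in $\Z^m\times\Z_p^\lambda$. We always have $\|r-r'\|_\infty\le\nu$. Hence each element of $\mathcal K_x$ comes from exactly one $r'$ in the box, which proves uniformity. The trial succeeds whenever $\|r'\|_\infty\le W-\nu$. This has probability at least $1-2m\nu/W=1/2$.
\end{proof}

The scheme is given in Figure~\ref{fig:scheme}. Given $\pk$, the pair $(r,z)$ in a key is uniform in $\mathcal K_x$, whichever trapdoor was used to draw it. When a circuit in our reductions generates keys, it stops after $\lambda$ trials per key. This changes probabilities by at most $n2^{-\lambda}$, which is negligible.

\begin{figure}[ht]
\fbox{\begin{minipage}{0.96\textwidth}
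$\Setup$: Draw $A$, $u$ and binary matrices $R_0,\dots,R_s$ uniformly. Put $B_0=AR_0-J$ and $B_a=AR_a$ for $a\ge1$. The master secret $(R_a)_a$ is a trapdoor for $(1,0,\dots,0)$.

\medskip
$\Key(x)$: Draw $(r,z)$ uniformly from $\mathcal K_x$ by repeating the trial of Lemma~\ref{lem:sample}, in which $\Delta=1$. Output $(x,z,w)$, where
\[
w=\big(1,\ -r,\ -\bin(\hat x_0z),\ \dots,\ -\bin(\hat x_sz)\big).
\]

$\Enc(\pk,\tau,b)$: Independently for each $v\in V$, do the following. Let $\pi^v=(-v,\hat\tau_1,\dots,\hat\tau_s)$. Draw a uniform $\sigma_v\in\Z_p^\lambda$, noise $\zeta\sim\chi^m$ and $\zeta'\sim\chi$, and uniform $R'_0,\dots,R'_s\in\zo^{m\times\lambda\ell}$. Set
\[
\bc_v=\Big(\sigma_v^\top u+\zeta'+b\lfloor p/2\rfloor,\quad
\sigma_v^\top A+\zeta^\top,\quad
\big(\sigma_v^\top(B_a+H(\pi^v_a)J)+\zeta^\top R'_a\big)_{a=0}^s\Big).
\]
\end{minipage}}
\caption{The encryption scheme.}\label{fig:scheme}
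\end{figure}

\begin{proof}[Proof of parts (a) and (b)]
We have $\sum_a\pi_a^v\hat x_a=\tau*x-v$. Substituting~\eqref{eq:key} into $\ip{\bc_v}{w}$ gives the identity in (a), with
\[
\xi=\zeta'-\zeta^\top\Big(r+\sum_aR'_a\bin(\hat x_az)\Big).
\]
This term does not involve $\sigma_v$. Its magnitude is at most $\lambda+m\lambda(W+\nu)=O(\lambda^5\ell^3)$, which is below $p/\sqrt\lambda$ for large $\lambda$.

For (b), the matrix $A$ has rank $\lambda$ except with probability $p^{\lambda-m}$. Fix such an $A$. In a trial we have $z=Ar'-u$, where $r'$ is uniform in a box whose side has between $4$ and $p$ integers. Fixing the coordinates of $r'$ outside $\lambda$ independent columns shows that each value of $z$ has probability at most $4^{-\lambda}$. Conditioning on success at most doubles this. The keys are independent given $\pk$. Hence the probability that $z_j\in\F z_{j'}$ for some $j\ne j'$ is at most $2n^2|\F|4^{-\lambda}=o(1)$.
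\end{proof}

\subsection{Policies that exclude every identity}

Fix a pirate $\mathcal M$ as in part (c). Let $\mathcal E$ be any distribution of $(\tau,x_1,\dots,x_n)$. Run the standard experiment with the policy and identities drawn from $\mathcal E$, independently of $\Setup$, and define
\[
\adv(\mathcal E)=\E\big[(-1)^{h(\ct)+b}\big]=\Pr[h(\ct)=1\mid b=1]-\Pr[h(\ct)=1\mid b=0].
\]
The decoder is correct with probability $(1+\adv(\mathcal E))/2$. Given a sample from $\mathcal E$, the rest of the experiment is a feasible computation.

\begin{lemma}\label{lem:abe}
If $\tau$ always excludes all of $x_1,\dots,x_n$ under $\mathcal E$, then $|\adv(\mathcal E)|$ is negligible.
\end{lemma}

\begin{proof}
Fix $\tau$ and the identities. Change the encrypted bit from $0$ to $1$ in one component $\bc_v$ at a time. There are feasibly many components, so it suffices to show that each change has a negligible effect on $\Pr[h(\ct)=1]$.

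Fix $v\in V$. In all the games below, the other components are generated honestly from $\pk$. Each key is uniform in $\mathcal K_{x_j}$, or takes a default value if that set is empty.

\emph{Game 1.} Replace $B_0,\dots,B_s$ by uniform matrices. For our $m$, the bound in Lemma~\ref{lem:lhl} is at most $2^{-\lambda}$. Applying it to each of the $\nu$ columns shows that the experiment changes by at most $\nu2^{-\lambda}$.

\emph{Game 2.} Set $B_a=AR'_a-H(\pi^v_a)J$, using the same matrices $R'_a$ that appear in $\bc_v$. Apart from the public key, the experiment depends on these matrices only through $\zeta^\top R'_a$. Fix $\zeta$ and apply Lemma~\ref{lem:lhl} to each column with $\phi(r)=\zeta^\top r$. The distance from Game 1 is at most $\nu2^{-\lambda}$.

In Game 2, the matrices $R'_a$ form a trapdoor for $\pi^v$. Each $x_j$ is excluded and $v\in V$, so $\tau*x_j-v\ne0$. Lemma~\ref{lem:sample} therefore generates all the keys efficiently, with the right distribution. Moreover, the last $s+1$ blocks of $\bc_v$ equal $(\sigma_v^\top A+\zeta^\top)R'_a$. So a feasible circuit can run Game 2 from the $m+1$ LWE samples
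\[
(A,\ \sigma_v^\top A+\zeta^\top)\qquad\text{and}\qquad(u,\ \sigma_v^\top u+\zeta').
\]

\emph{Game 3.} Replace these samples by uniform ones. The effect is negligible by the hardness of LWE. The first coordinate of $\bc_v$ is now uniform and independent of everything else, so the game does not depend on the bit in $\bc_v$.
\end{proof}

\subsection{Excluding one more identity}

Let $\psi$ be the law of a sum of $\lambda-1$ independent samples from $\chi$. For a policy $\tau$, let $U_\tau$ be the following distribution on identities. The first $2\lambda-1$ coordinates are uniform, and the last is chosen so that $\ip\tau x$ equals an independent sample from $\psi$. Then $\tau$ excludes every identity in the support of $U_\tau$.

For $0\le i\le n$, define $\mathcal H_i$ as follows. The policy $\tau$ is uniform in $\Pi$. Given $\tau$, the identities are independent, with $x_j\sim U_\tau$ for $j\le i$ and $x_j$ uniform for $j>i$. So $\mathcal H_0$ gives the standard experiment, and Lemma~\ref{lem:abe} applies to $\mathcal H_n$.

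\paragraph{Families of policies.}
A \emph{family} is given by independent uniform vectors $\bs_1,\dots,\bs_{\lambda-1}\in\Z_p^\lambda$ and $\omega\in\Z_p^{2\lambda-1}$. Let $\mathbf 1_l$ be the $l$-th unit vector of $\Z_p^{\lambda-1}$. The members of the family are the policies
\[
\tau_y=\Big(\omega+\sum_{l}y_l\,(-\bs_l,\mathbf 1_l),\ 1\Big),\qquad y\in\zo^{\lambda-1}.
\]
They are distinct and all end in $1$. So any two of them are linearly independent.

To draw an identity \emph{planted} for the family, draw a uniform $\ba\in\Z_p^\lambda$ and independent $g_{l,0},g_{l,1}\sim\chi$ for each $l$. Put
\[
\bar x=\Big(\ba,\ \big(\ip{\bs_l}{\ba}+g_{l,1}-g_{l,0}\big)_{l}\Big),
\qquad
x=\Big(\bar x,\ \sum_lg_{l,0}-\ip\omega{\bar x}\Big).
\]
Since $\ip{(-\bs_l,\mathbf 1_l)}{\bar x}=g_{l,1}-g_{l,0}$, for every $y$ we have
\begin{equation}\label{eq:planted}
\ip{\tau_y}{x}=\sum_lg_{l,y_l}.
\end{equation}

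For $0\le i<n$, define $\mathcal F_i$ as follows. Draw a family and a uniform $y$, and put $\tau=\tau_y$. Let $x_1,\dots,x_i$ be independent planted identities, and let the others be uniform. Define $\mathcal F_i^+$ in the same way, except that $x_{i+1}\sim U_\tau$.

\begin{lemma}[Restoring the family]\label{lem:restore}
Both $|\adv(\mathcal H_i)-\adv(\mathcal F_i)|$ and $|\adv(\mathcal H_{i+1})-\adv(\mathcal F_i^+)|$ are negligible.
\end{lemma}

\begin{proof}
We show that feasible circuits have negligible advantage in distinguishing $(\tau,x_1,\dots,x_i)$ under $\mathcal F_i$ from the same tuple under $\mathcal H_i$. Both claims follow, because the remaining identities can be sampled from $\tau$.

Fix $y$. Since $\omega$ is uniform, $\tau=\tau_y$ is uniform in $\Pi$ and independent of the $\bs_l$. We may therefore sample $\tau$ in place of $\omega$. By~\eqref{eq:planted}, the last coordinate of a planted identity is then determined by $\tau$, $\bar x$ and $\sum_lg_{l,y_l}$. Coordinate $\lambda+l$ of $\bar x$ can be written as
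\[
(-1)^{y_l}\Big(\big[\ip{(-1)^{y_l}\bs_l}{\ba}+g_{l,1-y_l}\big]-g_{l,y_l}\Big).
\]
Across the $i$ planted identities, the bracketed terms are LWE samples for the uniform secret $(-1)^{y_l}\bs_l$. This secret and the noise terms $g_{l,1-y_l}$ are used nowhere else.

We can thus replace the bracketed terms by uniform values, one index $l$ at a time, at negligible total cost. Afterwards the vectors $\bar x$ are uniform and independent of $\tau$ and of all the $g_{l,y_l}$. Since $\sum_lg_{l,y_l}\sim\psi$, the identities are now independent samples from $U_\tau$.
\end{proof}

The next lemma is the only place where privacy is used.

\begin{lemma}[One step]\label{lem:step}
$|\adv(\mathcal F_i^+)-\adv(\mathcal F_i)|\le e^\eps\sqrt{p\,2^{1-\lambda}}+2\delta$.
\end{lemma}

\begin{proof}
Condition on the family, the output of $\Setup$, and all keys except key $i+1$. These have the same law in both experiments and are independent of $y$. For a decoder $h$, let $\val(h,y)\in[-1,1]$ be the expectation of $(-1)^{h(\ct)+b}$ when a uniform bit $b$ is encrypted under $\tau_y$.

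For $a\in\Z_p$, put $\rho(a)=p\Pr_{g\sim\psi}[g\equiv a]$. The density of $U_\tau$ with respect to the uniform distribution is $\rho(\ip\tau x)$. For uniform $a$ we have
\[
\E\rho(a)=1,\qquad \E|\rho(a)-1|\le2,\qquad \E(\rho(a)-1)^2\le p.
\]
Define
\[
Z(h,x)=\E_y\big[(\rho(\ip{\tau_y}x)-1)\,\val(h,y)\big],
\qquad
M(x)=\E_y\big|\rho(\ip{\tau_y}x)-1\big|.
\]
Then $|Z(h,x)|\le M(x)$, and $\E M(x)\le2$ for uniform $x$. The conditional difference between the two advantages is exactly $\E Z(h,x)$. Here $x$ is uniform, and $h$ is the pirate's output when key $i+1$ is $\Key(x)$.

Let $h'$ be the pirate's output when key $i+1$ is replaced by a fixed string. Apply~\eqref{eq:dp} to $|Z(\cdot,x)|$ for each $x$ and each key for $x$, and average:
\[
\E|Z(h,x)|\le e^\eps\E|Z(h',x)|+2\delta.
\]
The decoder $h'$ is independent of $x$. For uniform $x$, the values $\ip{\tau_y}x$ are uniform and pairwise independent. So for each fixed $h'$, the quantity $Z(h',x)$ is an average of $2^{\lambda-1}$ uncorrelated terms, each with mean $0$ and variance at most $p$. This gives $\E Z(h',x)^2\le p\,2^{1-\lambda}$, and Cauchy--Schwarz finishes the proof.
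\end{proof}

\begin{proof}[Proof of part (c)]
Since $e^\eps$ is feasible, the first term in Lemma~\ref{lem:step} is negligible. Pass from $\mathcal H_i$ to $\mathcal F_i$, then to $\mathcal F_i^+$, and then to $\mathcal H_{i+1}$. Lemmas~\ref{lem:restore} and~\ref{lem:step} show that the advantage changes by at most $2\delta$ plus a negligible amount, uniformly in $i$. Sum over the feasibly many values of $i$, and apply Lemma~\ref{lem:abe} to $\mathcal H_n$. We get $|\adv(\mathcal H_0)|\le2n\delta+o(1)$, which is the claim.
\end{proof}

\section{First Application: Conjunctions}

We prove Theorem~\ref{thm:conj} in two steps. First we show that a single component of the ciphertext carries a weak signal about $b$. Then we read that signal with a $k$-way conjunction.

\subsection{The signal in one component}

\begin{lemma}\label{lem:signal}
Suppose that $n/|\F|^2\to\infty$. In the standard experiment, draw $v$ uniformly from $V$ and put $Y_j=\cos(2\pi\ip{\bc_v}{w_j}/p)$. With probability $1-o(1)$,
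\[
\frac1n\sum_{j=1}^nY_j=\frac{(-1)^b+o(1)}{|\F|}.
\]
\end{lemma}

\begin{proof}
Let $I=\{j:\tau*x_j=v\}$. Given $\tau$ and $v$, its size is binomial with mean $n/|\F|\to\infty$. So $|I|=(1+o(1))n/|\F|$ with probability $1-o(1)$. For $j\in I$, Theorem~\ref{thm:main}(a) gives $Y_j=(-1)^b+O(1/\lambda)$.

Now condition on the keys, $\tau$, $b$, $v$ and the noise terms, and assume the event in Theorem~\ref{thm:main}(b). For $j\notin I$, the vectors $(\tau*x_j-v)z_j$ are pairwise linearly independent over $\Z_p$. As $\sigma_v$ is uniform, the corresponding values $\ip{\bc_v}{w_j}$ are uniform and pairwise independent. Hence $\sum_{j\notin I}Y_j$ has mean $0$ and variance at most $n$. By Chebyshev's inequality it is $o(n/|\F|)$ with probability $1-o(1)$.
\end{proof}

\subsection{Reading the signal with a conjunction}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
\emph{Parameters.} Choose $\mu$ with $c/\theta<\mu<\kappa+1/2$. Let $\lambda$ be the least power of two that is at least $(\log d)^\mu$. Since $\mu\theta>c>1$, the quantities $d,n,T$ are feasible for $\Lambda=2^{\lambda^\theta}$.

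Let $t$ be the largest power of two with $p^t\le2^k$. Then $t$ divides $\lambda$ and $t=\Theta(k/\log\lambda)$, so $L=\tilde O(\lambda^2/k)$. Pad vectors in $\Z_p^L$ with zeros and cut them into $k$ blocks of length $L'=\lceil L/k\rceil$. We write $w^{(l)}$ for the $l$-th block of $w$.

We use one attribute for each pair $(l,y)\in[k]\times\Z_p^{L'}$. Since $2\mu-2\kappa<1$,
\[
\log(kp^{L'})=\tilde O(1+\lambda^2/k^2)=o(\log d).
\]
So $d$ attributes suffice. The unused ones are set to $0$.

\emph{Records and queries.} Given a key $(x,z,w)$, draw $\varphi_1,\dots,\varphi_k\in\Z_p$ uniformly subject to $\sum_l\varphi_l=0$. Independently for each $(l,y)$, set that attribute to $1$ with probability
\[
\frac{1+\cos\big(2\pi(\ip y{w^{(l)}}+\varphi_l)/p\big)}2 .
\]
Given a ciphertext, draw $v\in V$ uniformly. The query is the conjunction of the $k$ attributes $(l,\bc_v^{(l)})$ for $l\in[k]$.

\emph{Analysis.} Fix the keys, the ciphertext and $v$, and put $\vartheta_l=2\pi(\ip{\bc_v^{(l)}}{w_j^{(l)}}+\varphi_l)/p$. Record $j$ satisfies the query with probability
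\[
\E_\varphi\prod_{l=1}^k\Big(\tfrac12+\tfrac14e^{\mathrm i\vartheta_l}+\tfrac14e^{-\mathrm i\vartheta_l}\Big)
=2^{-k}+2\cdot4^{-k}\,Y_j .
\]
Indeed, a term of the expanded product has nonzero expectation only if it takes the same frequency from every factor. To make $\Rec_j$ a finite circuit, round the attribute probabilities to $\lambda$ bits. This changes the displayed value by at most $k2^{-\lambda}=o(8^{-k})$.

Different records use independent coins, and $n\ge d=\omega(64^k)$. So $f^D(q)$ is within $o(8^{-k})$ of its conditional mean with probability $1-o(1)$. Lemma~\ref{lem:signal} applies because $|\F|\le2^k$. With probability $1-o(1)$ we obtain
\[
(-1)^b\big(f^D(q)-2^{-k}\big)\ge(2-o(1))\frac{4^{-k}}{|\F|}-o(8^{-k})>8^{-k}.
\]
This is an $8^{-k}$-embedding with threshold $2^{-k}$, and Corollary~\ref{cor:main} applies.
\end{proof}

\section{Second Application: Parities and Halfspaces}

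The \emph{indicators} of a vector $y\in\Z_p^N$ are the $Np$ bits $\mathbb I\{y_i=a\}$. In this section a record lists all low-degree monomials in the indicators of a key. An integer polynomial in the indicators is then a linear form in the record.

\subsection{Constant error using probabilistic polynomials}

The next lemma uses interpolation on a short window, as in Alman and Williams~\cite{AW15}.

\begin{lemma}\label{lem:poly}
Let $N\le\poly(\lambda)$ and $\bc\in\Z_p^N$. For each $\varphi\in\Z_p^N$ and each $g:\Z_p\to\zo$, there is an integer polynomial $P_{\varphi,g}$ of degree $\tilde O(\sqrt N)$ in the indicators with the following property. For every $y$, with probability at least $1-1/\lambda$ over uniform $\varphi$,
\[
P_{\varphi,g}(y)=g(\ip{\bc}y)\qquad\text{for all $g$ simultaneously.}
\]
The coefficients have $\poly(\lambda)$ bits and can be computed in time $2^{\tilde O(\sqrt N)}$.
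\end{lemma}

\begin{proof}
Let $a_i\in\{0,\dots,p-1\}$ be the residue of $\bc_iy_i+\varphi_i$. For $0\le j<\ell$, let $C_j$ count the indices $i$ for which bit $j$ of $a_i$ is $1$. Each such bit is a sum of indicators of $y$, and
\[
\ip{\bc}y\equiv\sum_j2^jC_j-\sum_i\varphi_i\pmod p.
\]
For fixed $y$, the $a_i$ are independent and uniform. So the mean of $C_j$ does not depend on $y$. Let $I_j$ be the set of integers within $R=\sqrt{N\ln(2\ell\lambda)}$ of this mean. By Hoeffding's inequality, $C_j\in I_j$ for all $j$ with probability at least $1-1/\lambda$.

Let $m_j=\min I_j$. On $I_j$, the functions $C\mapsto\binom{C-m_j}{i}$ for $0\le i<|I_j|$ form a triangular system with unit diagonal. So every integer-valued function on $I_j$ is an integer combination of them. By Vandermonde's identity, it is also an integer combination of the functions $\binom Ci$ with $i\le2R$. Now $\binom{C_j}i$ is the $i$-th elementary symmetric polynomial in the bits that $C_j$ counts.

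Thus for each $\gamma\in I_j$ there is an integer polynomial $E_{j,\gamma}$ of degree at most $2R$ that equals $\mathbb I\{C_j=\gamma\}$ whenever $C_j\in I_j$. Take
\[
P_{\varphi,g}=\sum_{(\gamma_j)\in\prod_jI_j}g\Big(\sum_j2^j\gamma_j-\sum_i\varphi_i\Big)\prod_jE_{j,\gamma_j}.
\]
Its degree is at most $2R\ell$, and the sum has $2^{O(\log^2\lambda)}$ terms. Expanding it directly gives the stated bounds on time and coefficients.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Choose $\mu$ with $c/\theta<\mu<6/5$. Let $\lambda$ be the least power of two that is at least $(\log d)^\mu$, and let $t$ be the least power of two that is at least $\lambda^{1/3}$. As before, $d,n,T$ are feasible. Now $L=\tilde O(\lambda^{5/3})$ and $|\F|=d^{o(1)}$.

Fix a basis of $\F$ over $\Z_p$. The $t$ coordinates of $\tau*x$ are linear forms in $x$. Apply Lemma~\ref{lem:poly} to the $i$-th form, with one random $\varphi$ for each $i$. This gives polynomials $P_{i,a}(x)$ for the tests $(\tau*x)_i=a$, where $a\in\Z_p$. Apply the lemma to each $\bc_v$ to get a polynomial $P_v(w)$ for the test $|\ip{\bc_v}w|<p/4$. Put
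\[
P(x,w)=\sum_{v\in V}P_v(w)\prod_{i=1}^tP_{i,v_i}(x).
\]
Its degree is $\tilde O(t\sqrt\lambda+\sqrt L)=\tilde O(\lambda^{5/6})$. There are $2^{\tilde O(\lambda^{5/6})}=d^{o(1)}$ monomials of at most this degree in the indicators of $(x,w)$. The record lists their values, padded with zeros. The parity query consists of the coefficients of $P$ modulo $2$. The halfspace query is $P\ge1$.

Consider one key. Suppose that $\tau$ does not exclude it, that the $t$ applications of the lemma to $x$ succeed, and that the application to $\bc_{\tau*x}$ succeeds. Then every term of $P$ with $v\ne\tau*x$ is exactly zero. The remaining term equals $1-b$ by Theorem~\ref{thm:main}(a). So both queries evaluate to $1-b$ on this record.

These conditions fail with probability at most $(2\lambda^2+1)/p+(t+1)/\lambda=o(1)$. By Markov's inequality, $f^D(q)=1-b\pm o(1)$ with probability $1-o(1)$. For every constant $\alpha<1/2$, this is an $\alpha$-embedding with threshold $1/2$. Apply Corollary~\ref{cor:main}.
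\end{proof}

\subsection{Halfspaces from the standard assumption}

\begin{proof}[Proof of Theorem~\ref{thm:std}]
Take $t=1$, so that $\F=\Z_p$ and $\tau*x=\ip\tau x$. Represent elements of $\Z_p$ by integers in $[0,p)$, and compute the following inner products over $\Z$:
\[
X=\sum_i\tau_ix_i\in[0,2\lambda p^2),
\qquad
X_v=\sum_i(\bc_v)_iw_i\in[0,Lp^2).
\]
A \emph{guess} is a pair of integers $(a,a')$ with $0\le a<2\lambda p^2$ and $0\le a'\le Lp$. Let $\Gamma=\poly(\lambda)$ be the number of guesses. For a guess, put $v=a\bmod p$ and define
\[
P_{a,a'}=
\begin{cases}
p^2-p^2(X-a)^2-16(X_v-a'p)^2&\text{if }v\in V,\\
0&\text{otherwise.}
\end{cases}
\]
This is a quadratic integer polynomial in the indicators of $(x,w)$. It is at least $1$ exactly when $v\in V$, $X=a$ and $|X_v-a'p|<p/4$. By Theorem~\ref{thm:main}(a), no guess passes this test when $b=1$. When $b=0$, exactly one guess passes for each key that is not excluded, and none passes for an excluded key.

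Let $K=\lambda\Gamma^2$, and give the $j$-th key the tag $j\bmod K$. Its record lists all products of a tag indicator with a monomial of degree at most $2$ in the indicators of $(x,w)$. The query draws an independent uniform guess $(a_g,a'_g)$ for each tag $g$, and is the halfspace
\[
\sum_g\mathbb I\{\text{tag}=g\}\,P_{a_g,a_g'}\ge1.
\]
This needs at most $\lambda^C$ attributes for an absolute constant $C$, which we take large enough that $\lambda^C\ge\max(K,3\Gamma)$. Let $\lambda$ be the largest power of two with $\lambda^C\le d$. Then $d^c=\poly(\lambda)$ is feasible, and $n\ge K$.

If $b=1$, then $f^D(q)=0$. Suppose $b=0$. By Markov's inequality, with probability $1-o(1)$ only an $o(1)$ fraction of the keys is excluded. In that case $f^D(q)$ has mean $(1-o(1))/\Gamma$ over the guesses. It is a sum of independent contributions from the tags, and each tag holds at most a $2/K$ fraction of the records. So its variance is at most $2/K=o(\Gamma^{-2})$, and $f^D(q)=(1\pm o(1))/\Gamma$ with probability $1-o(1)$. Since $1/d\le1/(3\Gamma)$, we have a $(1/d)$-embedding with threshold $1/(2\Gamma)$. Apply Corollary~\ref{cor:main}.
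\end{proof}

\section{Conclusion and open problems}

Under LWE, knowing the query distribution and being allowed to fail on nearly half of it does not make private release efficient for conjunctions, parities or halfspaces. In each case polynomially many records suffice for an unbounded algorithm, so the obstruction is purely computational.

Two parts of the question in~\cite{HRS12} are not settled by our proof. First, the signal read by our conjunctions decays exponentially in $k$, so we do not reach constant error for that class.

\begin{openQ}
Is distribution-free release of conjunctions hard for some constant error $\alpha>0$?
\end{openQ}

Second, the challenge query in our hybrids is one that the algorithm has not examined. An algorithm with time $\poly(d^k)$ can examine every $k$-way conjunction, and the LWE instances we use are then within its reach.

\begin{openQ}
Can $k$-way conjunctions be released privately from $\poly(d,1/\alpha)$ records in time $\poly(d^k,1/\alpha)$?
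\end{openQ}

\end{document}
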